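# The generic band structure of periodic Schrödinger operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Thom transversality theorem for the Bloch eigenvalues of periodic Schrödinger operators. It holds in every dimension, for all bands, for scalar and matrix potentials, within every crystallographic symmetry class, and for magnetic operators. For a generic potential without extra symmetry, it implies that bands never cross when $d\le2$, cross only at conical Weyl points when $d=3$, and are Morse functions wherever they are simple. Critical values coincide only when symmetry forces them to. We also show that the conjecture that all band extrema are generically simple and nondegenerate holds exactly for $d\le 2$.

## 1. Introduction

Jones, Latushkin and Marangell [JLM] compute the Morse index of a matrix Hill operator at a fixed quasimomentum. The dependence of this index on quasimomentum and energy is governed by the crossings and critical points of the band functions $\lambda_1(k)\le\lambda_2(k)\le\cdots$.

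Since von Neumann–Wigner [vNW], Herring [He] and van Hove [vH], the bands of a generic crystal have been expected to behave like the eigenvalues of a generic family of Hermitian matrices. The difficulty is that one function $V(x)$ controls all the fibres at once. The expectation appears in three conjectures:

- Generically, the band functions are Morse functions (Colin de Verdière [CdV]; see also [DKS]).
- Generically, extrema of band functions belong to a single band and are isolated and nondegenerate [Ku, Conjecture 5.25].
- For $d=3$, the smooth potentials all of whose degeneracies are conical form a dense open set (Drouot [Dr, Conjecture 1]).

### Previous results

For the scalar operator $-\Delta+V$ with $d\ge2$, the best results I know are these. Colin de Verdière [CdV] proved the Morse property for $d=2$, finitely many bands and *small* generic potentials. Kirsch and Simon [KS] treated the bottom of the spectrum. Klopp and Ralston [KR] proved that gap edges are generically simple. For $d=2$, Filonov and Kachkovskiy [FK] proved that global band extrema are isolated, and Parnovski and Shterenberg [PS] made gap edges nondegenerate by enlarging the period.

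Recently, Tao and Yang [TY] proved in all dimensions that, for a residual set of bounded potentials, each *gap edge* is attained at finitely many points, all nondegenerate. That theorem does not address other critical points or band crossings.

Drouot [Dr] proved that conical crossings are generic for families of matrices. Lyman and Weinstein [LW] constructed stable Weyl points for magnetic operators.

### Setting

Let $\Gamma\subset\mathbb R^d$ be a lattice, $\mathbb T=\mathbb R^d/\Gamma$, $\mathbb T^*=\mathbb R^d/\Gamma^*$ and $D=-i\nabla$. Fix a smooth, periodic, real, positive definite $d\times d$ matrix $a(x)$, and a finite $p\ge2$ with $p>d$. We study
$$H_V=D\cdot aD+V\quad\text{on }L^2(\mathbb R^d;\mathbb C^n),\qquad V\in Y,$$
in two cases.

**(R) Real potentials.** Here $d,n\ge1$, and $G$ is a crystallographic group with translation lattice $\Gamma$ that commutes with $D\cdot aD$. The space $Y$ consists of the $G$-invariant functions in $L^p(\mathbb T;\mathrm{Sym}_n(\mathbb R))$. The symmetry group $\hat G$ is generated by $G$ and complex conjugation. The basic case is $G=\Gamma$.

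**(M) Electromagnetic potentials.** Here $d\ge2$, $n=1$, $\hat G=G=\Gamma$, and
$$Y=\{b\cdot D+D\cdot b+c:\ b\in W^{1,p}(\mathbb T;\mathbb R^d),\ c\in L^p(\mathbb T;\mathbb R)\}.$$
These are the operators $(D-\mathbf A)\cdot a(D-\mathbf A)+c'$, after the bianalytic substitution $b=-a\mathbf A$, $c=c'+\mathbf A\cdot a\mathbf A$.

A subset of $Y$ is **thin** if it is covered by countably many zero sets of nonzero real-analytic functions on connected open subsets of $Y$. A property is **generic** if it holds outside a thin set. By Lemma 7, a generic property holds on a residual subset of $L^p$, $L^\infty$, $C^r$ or $C^\infty$, and almost surely for natural random potentials.

### New results

**Theorem 1.** *Let $G=\Gamma$. For generic $V\in Y$ the following hold for all $j,m\ge1$.*

*(a) The set $\Sigma_{j,m}$ on which $\lambda_j=\dots=\lambda_{j+m-1}$ has multiplicity exactly $m$ is an analytic submanifold of $\mathbb T^*$ of codimension $m^2-1$, possibly empty. In particular, no bands cross if $d\le2$. If $d=3$, each band has finitely many crossings, and each is a Weyl point:*
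$$\lambda_\pm(k_0+\kappa)=E+v\cdot\kappa\pm|B\kappa|+O(|\kappa|^2),\qquad\det B\ne0 .$$

*(b) The restriction of $\lambda_j$ to $\Sigma_{j,m}$ has finitely many critical points, all nondegenerate.*

*(c) Distinct critical points, over all $j$ and $m$, have distinct energies, except for the pairs $\pm k$ in case (R).*

*(d) Each endpoint of the spectrum is attained by a simple eigenvalue with definite Hessian. It is attained on exactly one set $\{k,-k\}$ in case (R), and at exactly one point in case (M).*

Isolated points of a manifold count as critical points.

Theorem 1 proves the Morse conjecture wherever the bands are simple, which for $d\le2$ is everywhere. Part (d) contains the theorems of [KR] and [TY], and adds uniqueness. Part (a) proves the density in Drouot's conjecture. It also gives openness for any finite number of bands, because transversal zeros are stable. I make no claim about openness for all bands simultaneously.

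For general $G$ we need some notation. Let $K\subset\hat G$ be the stabilizer of $k\in\mathbb T^*$, and let $F\subset\mathbb R^d$ be the space of tangent directions fixed by $K$. For an eigenvalue at $k$, let $\mathcal A$ be the real space of self-adjoint operators on its eigenspace that commute with $K$. Let $h$ be the matrix of the operator on the corresponding spectral subspace near $k$, in an analytic orthonormal basis.

A **stratum** is the set of $k$ at which the stabilizer is a given group and a given set $I$ is exactly the set of indices of one eigenvalue.

**Theorem 2.** *For any $G$ and generic $V\in Y$:*

*(a) At each point of a stratum, the traceless part of $dh$ maps $F$ onto the traceless part of $\mathcal A$. The stratum is locally an analytic manifold of dimension $\dim F-\dim\mathcal A+1$.*

*(b) On each stratum the eigenvalue has finitely many critical points, all nondegenerate. At a critical point of a simple eigenvalue, the full $d\times d$ Hessian is nondegenerate.*

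*(c) Critical points with equal energy lie in one $\hat G$-orbit.*

*(d) Each endpoint $E$ of the spectrum is attained on exactly one orbit. At each point $k$ of that orbit, $\dim\mathcal A=1$, and $|\lambda_j(k+\kappa)-E|\ge c|\kappa|^2$ for all $j$, small $\kappa$ and some $c>0$.*

The restriction to spectral endpoints in (d) cannot be removed when $d\ge3$.

**Theorem 3.** *For each $d\ge3$ there are a lattice and a nonempty open set of real scalar potentials such that, for $-\Delta+V$, one has $\lambda_1=\lambda_2$ at every global maximum point of $\lambda_1$.*

Thus [Ku, Conjecture 5.25] for $-\Delta+V$, read for all band extrema, is true for $d\le2$ and false for $d\ge3$. Together with Theorem 1, this also gives stable Weyl points without a magnetic field.

Theorems 1 and 2 follow from a transversality theorem for jets of any order at any finite number of points (Theorem 5). Its main ingredient is Theorem 4: generically, products of Bloch waves and their $k$-derivatives satisfy only the linear relations forced by symmetry.

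The use of transversality in spectral theory goes back to Arnold and to Uhlenbeck [Uh]. The closest precedent for Theorem 4 is the work of Greilhuber and Kepplinger [GK]. Using unique continuation, they show that quadratic relations within one Laplace eigenspace of a closed manifold occur only in infinite codimension. Here we must handle several energies and quasimomenta together, with $k$-derivatives of every order.

## 2. The two main tools

### Frames

Let $L^2_k$ be the space of locally square integrable functions with $f(x+\ell)=e^{ik\cdot\ell}f(x)$ for $\ell\in\Gamma$. Analyticity in $k$ and norm estimates refer to the periodic parts $e^{-ik\cdot x}f$. For matrices with columns in $L^2_k$, put $\langle f,f'\rangle=\int_{\mathbb T}f^*f'$.

Elements of $Y$ are compact operators $H^2(\mathbb T)\to L^2(\mathbb T)$. Hence analytic perturbation theory [Ka] applies jointly in $(V,k)$.

A **cluster** for $V_0$ is a pair $(k_0,I)$, where $I$ is a finite set of $m\ge1$ indices and $\lambda_i(k_0)\neq\lambda_j(k_0)$ for $i\in I$, $j\notin I$. The spectral projection $P(V,k)$ of the bands in $I$ is analytic near $(V_0,k_0)$. A **frame** is an analytic family $\psi(V,k)$ of $n\times m$ matrix functions whose columns are an orthonormal basis of $\operatorname{Ran}P$. With $h=\langle\psi,H_V\psi\rangle$ we have
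$$H_V\psi=\psi h. \tag{1}$$
An orthonormal basis $\psi_0$ at $(V_0,k_0)$ determines the frame
$$\psi(V,k_0+\kappa)=f\langle f,f\rangle^{-1/2},\qquad f=P(V,k_0+\kappa)\,e^{i\kappa\cdot x}\psi_0. \tag{2}$$

For $g\in\hat G$, the superscript $(g)$ denotes complex conjugation if $g$ is antiunitary, and the identity otherwise. The action $U_gf(x)=f(g^{-1}x)^{(g)}$ maps $L^2_k$ to $L^2_{gk}$, where $k\mapsto gk$ is orthogonal.

For $g$ in the stabilizer $K$ of $k_0$, write $U_g\psi_0=\psi_0\sigma_g$. Since $U_g$ commutes with $H_V$, the frame (2) satisfies
$$U_g\psi(V,k_0+\kappa)=\zeta(g,\kappa)\,\psi(V,k_0+g\kappa)\,\sigma_g, \tag{3}$$
where $\zeta$ is a scalar of modulus one, independent of $V$.

### Bloch kernels

A **Bloch kernel** of $H_V$ is a finite sum
$$\gamma(x,y)=\sum_{j=1}^N\sum_{|\alpha|\le r}\partial_k^\alpha\big[\psi_j(k,x)\,C_{j\alpha}\,\psi_j(k,y)^*\big]_{k=k_j}, \tag{4}$$
with frames $\psi_j$ and Hermitian matrices $C_{j\alpha}$. Here $\partial_k$ acts on the full Bloch waves, including the factors $e^{ik\cdot x}$. By the Leibniz rule, this class of kernels does not depend on the choice of frames.

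Each kernel satisfies $\gamma(x+\ell,y+\ell)=\gamma(x,y)=\gamma(y,x)^*$. Let $\gamma^\natural$ be the average of $\gamma(g^{-1}x,g^{-1}y)^{(g)}$ over the finite group $\hat G/\Gamma$. For a periodic differential operator $L$, put
$$\operatorname{Tr}(L\gamma)=\int_{\mathbb T}\operatorname{tr}(L_x\gamma)(x,x)\,dx=\sum_{j,\alpha}\operatorname{tr}\big(C_{j\alpha}\,\partial_k^\alpha\langle\psi_j,L\psi_j\rangle(k_j)\big).$$

**Theorem 4.** *For generic $V$, every Bloch kernel of $H_V$ with $\operatorname{Tr}(W\gamma)=0$ for all $W\in Y$ satisfies $\gamma^\natural=0$.*

### Jets

The finite group $K/\Gamma$ acts on $m\times m$ matrix functions of $\kappa\in\mathbb R^d$ by
$$(g\cdot M)(\kappa)=\sigma_gM(g^{-1}\kappa)^{(g)}\sigma_g^* .$$
Call the fixed functions **equivariant**. Let $\mathcal J^r$ be the real space of equivariant Hermitian polynomials of degree at most $r$.

By (3), both $h$ and $\langle\psi,W\psi\rangle$, for $W\in Y$, are equivariant. Their Taylor polynomials at any nearby point of $k_0+F$ therefore lie in $\mathcal J^r$. At such a point, if the cluster consists of one eigenvalue, then $\mathcal J^0=\mathcal A$.

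Call clusters $(k_j,I_j)$, $1\le j\le N$, **separated** if $I_i\cap I_j=\emptyset$ whenever $i\ne j$ and $k_i,k_j$ lie in one $\hat G$-orbit in $\mathbb T^*$. Separated clusters for $V_0$, with the frames (2), define a **chart**. This is a small neighbourhood of $(V_0,0)$ in $Y\times\prod_jF_j$, together with the analytic map
$$J(V,\kappa)=\big(j^r_{k_j+\kappa_j}h_j(V,\cdot)\big)_{j=1}^N\ \in\ \mathcal J=\bigoplus_j\mathcal J^r_j .$$
Here $j^r$ denotes the Taylor polynomial of degree $r$ in all $d$ variables. On a small chart the clusters remain separated and the stabilizers remain $K_j$.

Conversely, every point near $k_j$ with stabilizer $K_j$ lies in $k_j+F_j$. Since $Y$ is separable, countably many charts cover all separated configurations for all $V$.

A **gauge transformation** of $\mathcal J$ is a linear map $M_j\mapsto j^r(e^{-A_j}M_je^{A_j})$, where the $A_j$ are equivariant skew-Hermitian polynomials. It corresponds to a change of frame.

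**Theorem 5 (jet transversality).** *Fix a chart and $r\ge0$.*

*(i) For generic $V$, at every point $(V,\kappa)$ of the chart, the map $Y\to\mathcal J$ given by $W\mapsto\big(j^r\langle\psi_j,W\psi_j\rangle\big)_j$ is onto.*

*(ii) If $S\subset\mathcal J$ is a gauge-invariant analytic submanifold, then $J(V,\cdot)$ is transversal to $S$ for generic $V$.*

*(iii) If $S\subset\mathcal J$ is a gauge-invariant semialgebraic set of codimension greater than $\sum_j\dim F_j$, then $J(V,\cdot)$ avoids $S$ for generic $V$.*

## 3. Thin sets

**Lemma 6.** *Let $Z$ be the common zero set of countably many analytic functions on an open set $O\subset Y\times\mathbb R^s$. Either the projection of $Z$ to $Y$ is thin, or there is an analytic map $t(V)$ on a nonempty open subset of $Y$ with $(V,t(V))\in Z$.*

*Proof.* Suppose there is no such map, and induct on $s$. If $s=0$, then on each component of $O$ one of the functions is not identically zero. So $Z$ is thin.

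Let $s\ge1$, write $t=(t',t_s)$, and consider a point of $Z$. Suppose first that all $t_s$-derivatives of all the functions vanish there. Then $Z$ contains a segment in the $t_s$ direction through the point. So some point of $Z$ with the same $V$ has $t_s$ rational.

Otherwise, the point lies in a set $\{\partial_{t_s}^jf=0,\ \partial_{t_s}^{j+1}f\ne0\}$, where $f$ is one of the functions. By the analytic implicit function theorem and separability, this set is a countable union of analytic graphs $t_s=\vartheta(V,t')$.

On each rational slice and each graph we obtain the same problem with $s-1$ parameters. The induction hypothesis finishes the proof. ∎

**Lemma 7.** *Let $Z\subset Y$ be thin.*

*(i) If a Fréchet space $Y'$ embeds continuously and densely in $Y$, then $Z\cap Y'$ is meagre in $Y'$.*

*(ii) Suppose the $e_i$ span a dense subspace of $Y$, the $\xi_i$ are independent real random variables with densities, and $V=\sum\xi_ie_i$ converges almost surely. Then $V\notin Z$ almost surely.*

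*Proof.* In case (i), choose $e_i\in Y'$ dense in $Y$. At a zero of a nonzero analytic function $f$ on a connected set, some iterated derivative along the $e_i$ is nonzero. Taking one of least order, we cover $Z$ by countably many sets
$$\{f_1=0,\ \partial_{e_i}f_1\neq0\},$$
with $f_1$ analytic. Each such set is locally closed and meets every line parallel to $e_i$ in a countable set. It is therefore nowhere dense in $Y'$. By Fubini's theorem it has probability zero. ∎

## 4. Proof of Theorem 4

### Step 1. A relation that persists

Countably many analytic families $\gamma_{V,t}$, with $t=(k_j,C_{j\alpha})$ finite-dimensional, contain all Bloch kernels. Fix one family. The condition $\gamma^\natural_{V,t}\ne0$ is open. On this open set apply Lemma 6 to the functions $\operatorname{Tr}(W'\gamma_{V,t})$, with $W'$ in a countable dense subset of $Y$.

If the theorem fails, then for some family we obtain an analytic map $t(V)$ on an open set such that
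$$\gamma^\natural_{V,t(V)}\neq0,\qquad\operatorname{Tr}(W'\gamma_{V,t(V)})=0\quad\text{for all }W'\in Y. \tag{5}$$
Choose a smooth $V$ in this open set, and write $H=H_V$ and $\gamma=\gamma_{V,t(V)}$. By elliptic regularity, the frames and their $k$-derivatives are smooth in $x$. We will show that $\gamma^\natural=0$.

### Step 2. Differentiating the relation

For a cluster, let $\mathcal Rf$ be the unique solution $\Phi$ of
$$H\Phi-\Phi h=(1-P)f,\qquad P\Phi=0.$$
With a contour enclosing exactly the eigenvalues of the cluster,
$$\mathcal Rf=\frac1{2\pi i}\oint(H-z)^{-1}(1-P)f\,(z-h)^{-1}\,dz .$$
Thus $\mathcal R$ is bounded on $L^2$ and analytic in $k$.

Let a dot denote the derivative in $V$ in the direction $W$. Differentiating (1) and applying $1-P$ gives
$$\dot\psi=-\mathcal R(W\psi)+\psi A,\qquad A=\langle\psi,\dot\psi\rangle=-A^*. \tag{6}$$
Define a complex bilinear form on $Y\otimes\mathbb C$ by
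$$\mathcal B(W',W)=\sum_{j,\alpha}\operatorname{tr}\Big(C_{j\alpha}\,\partial_k^\alpha\big\langle\psi_j,W'\mathcal R_j(W\psi_j)\big\rangle(k_j)\Big).$$

Now differentiate the identity in (5) in the direction $W$. The first term of (6) contributes $-2\operatorname{Re}\mathcal B(W',W)$. The term $\psi A$ and the variation of $t(V)$ contribute a finite sum $\sum_il_i(W)e_i(W')$. Here the $l_i$ are bounded linear functionals, and the $e_i(W')$ are entries of the matrices $\partial_k^\beta\langle\psi_j,W'\psi_j\rangle(k_j)$.

Extend this identity complex bilinearly, writing $(W_1+iW_2)^*=W_1-iW_2$ for $W_1,W_2\in Y$. We obtain
$$\mathcal B(W',W)+\overline{\mathcal B(W'^*,W^*)}=\sum_il_i(W)\,e_i(W'),\qquad W,W'\in Y\otimes\mathbb C. \tag{7}$$

### Step 3. Oscillating perturbations

Choose:

- a smooth, real, $G$-invariant function $\varphi$;
- a smooth multiplication operator $w\in Y$;
- a smooth $X\in Y$ that commutes with multiplication by $\varphi$.

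Assume that $\nabla\varphi\ne0$ on the supports of $w$ and $X$. In (7) take
$$W=e^{i\tau\varphi}w,\qquad W'=e^{-i\tau\varphi}X,\qquad\tau\to+\infty .$$
Both belong to $Y\otimes\mathbb C$, and the star replaces $\varphi$ by $-\varphi$. We have $l_i(W)=O(1)$, while $e_i(W')=O(\tau^{-\infty})$ by nonstationary phase. So the right side of (7) is $O(\tau^{-\infty})$.

To expand the left side, write
$$e^{-i\tau\varphi}He^{i\tau\varphi}=\tau^2q+\tau T+H,\qquad q=\nabla\varphi\cdot a\nabla\varphi .$$
The operator $T$ is scalar and of first order, with principal part $2a\nabla\varphi\cdot D$. Define differential operators $L_\nu=L_\nu^\varphi$, supported in $\operatorname{supp}w$, by
$$L_{-1}=0,\qquad L_0=w/q,\qquad L_\nu=-q^{-1}\big(TL_{\nu-1}+[H,L_{\nu-2}]\big).$$
They commute with $G$. They do not depend on the cluster or on $k$, which lets us treat all terms of (4) together.

Since $H$ has scalar principal part, induction shows that $L_\nu$ has order at most $\nu$ and
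$$L_\nu=q^{-\nu-1}w\,(-2a\nabla\varphi\cdot D)^\nu+\text{terms of order less than }\nu. \tag{8}$$

Fix $\nu_0$ and put $\Phi=e^{i\tau\varphi}\sum_{\nu=0}^{\nu_0}\tau^{-2-\nu}L_\nu\psi$. By (1),
$$HL_\nu\psi-(L_\nu\psi)h=[H,L_\nu]\psi .$$
The recursion therefore gives $H\Phi-\Phi h=W\psi+O(\tau^{-\nu_0-1})$. Also $P\Phi=\psi\langle\psi,\Phi\rangle=O(\tau^{-\infty})$, by nonstationary phase. Applying $\mathcal R$, we get
$$\mathcal R(W\psi)=\Phi+O(\tau^{-\nu_0-1}).$$
These estimates hold in $L^2$, together with all $k$-derivatives of order at most $r$.

The functions $W'^*\psi$ and their $k$-derivatives are bounded in $L^2$, and $W'e^{i\tau\varphi}=X$. Hence
$$\mathcal B(W',W)=\sum_{\nu=0}^{\nu_0}\tau^{-2-\nu}\operatorname{Tr}(XL_\nu^\varphi\gamma)+O(\tau^{-\nu_0-1}).$$
As $\nu_0$ is arbitrary, (7) implies
$$\operatorname{Tr}(XL^\varphi_\nu\gamma)+\overline{\operatorname{Tr}(XL^{-\varphi}_\nu\gamma)}=0\qquad\text{for every }\nu\ge0. \tag{9}$$

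### Step 4. The kernel vanishes to finite order on the diagonal

Let $p_k$ be the characteristic polynomial of $h(k)$. By (1) and Cayley–Hamilton, $p_k(H)\psi(k)=0$. Differentiation and induction give
$$p_k(H)^{|\alpha|+1}\partial_k^\alpha\psi(k)=0.$$
Thus the columns of $\gamma^\natural(\cdot,y)$ are annihilated by a nonzero polynomial in $H$.

We use Aronszajn's strong unique continuation theorem [Ar], which includes systems with scalar principal part: a smooth solution of $(H-\lambda)u=0$ on $\mathbb R^d$ that vanishes to infinite order at a point is zero. The same conclusion follows for solutions of $\prod_i(H-z_i)u=0$, by removing one factor at a time.

Since $\gamma^\natural\ne0$, there is therefore a least $\mu\ge0$ for which
$$Q(x;\xi)=(\xi\cdot D_x)^\mu\gamma^\natural(x,y)\big|_{y=x}$$
is not identically zero. All derivatives of $\gamma^\natural$ in $(x,y)$ of order less than $\mu$ vanish on the diagonal, because $\partial_x+\partial_y$ is tangent to it.

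Points with trivial stabilizer in $G$ are dense. Choose such a point $x_0$ with $Q(x_0;\cdot)\not\equiv0$. Let $\chi\not\equiv0$ be a smooth real function supported in a very small ball about $x_0$. On that ball take $\varphi=\omega\cdot x$, with $\omega\ne0$ chosen below. The $G$-translates of a slightly larger ball are disjoint, so all these local choices extend $G$-invariantly.

### Step 5. The contradiction in case (R)

Here $H$ is real, and $T$ changes sign both under conjugation and under $\varphi\mapsto-\varphi$. So $\overline{L_\nu^{-\varphi}}=L_\nu^\varphi$. Using also $G$-invariance, (9) becomes
$$\operatorname{Tr}(XL_\nu\gamma^\natural)=0 .$$

Choose $\omega$ with $Q(x_0;a(x_0)\omega)\ne0$. Products of two real symmetric matrices span all matrices, since $E_{ij}=E_{ii}(E_{ij}+E_{ji})$ for $i\neq j$. Hence there are real symmetric matrices $\Theta,\Theta'$ with
$$\operatorname{tr}\big(\Theta'\Theta\, Q(x_0;a(x_0)\omega)\big)\ne0.$$
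Take $w=\chi\Theta$, $X=\chi\Theta'$ and $\nu=\mu$. By (8) and the minimality of $\mu$,
$$0=\int\chi^2q^{-\mu-1}\operatorname{tr}\big(\Theta'\Theta\,Q(x;a(x)\omega)\big)\,dx .$$
This is false when the ball is small enough.

### Step 6. The contradiction in case (M)

Now $\gamma^\natural=\gamma$. The polynomial $Q$ is real. Indeed, $\gamma$ is Hermitian, and in derivatives of order $\mu$ on the diagonal $D_y$ may be replaced by $-D_x$.

If $\mu$ is even, choose $\omega$ as in Step 5, and take $w=X=\chi$ and $\nu=\mu$. Both terms in (9) equal
$$2^\mu\int\chi^2q^{-\mu-1}Q(x;a\omega)\,dx,$$
which is nonzero for a small ball.

If $\mu$ is odd, then $Q(x_0;\cdot)$ is not constant on the ellipsoid $\xi\cdot a(x_0)^{-1}\xi=1$. This ellipsoid is connected because $d\ge2$. So at some point $\xi$ of it there is a tangent vector $\beta$ with $\beta\cdot\nabla_\xi Q(x_0;\xi)\ne0$.

Put $\omega=a(x_0)^{-1}\xi$, so that $\beta\cdot\omega=0$. Then $X=\chi\beta\cdot D+D\cdot\beta\chi$ commutes with $\varphi$. Take $w=\chi$ and $\nu=\mu-1$, which is even. By (8), both terms in (9) equal
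$$\frac{2^\mu}{\mu}\int\chi^2q^{-\mu}\,(\beta\cdot\nabla_\xi Q)(x;a\omega)\,dx,$$
which is again nonzero for a small ball. This contradicts (9) and proves Theorem 4. ∎

## 5. Proof of Theorem 5

**Lemma 8.** *Take finitely many clusters whose index sets are disjoint whenever their quasimomenta agree in $\mathbb T^*$. The columns of all the $\partial_k^\alpha\psi$ at these clusters are linearly independent functions on $\mathbb R^d$.*

*Proof.* For $\ell\in\Gamma$,
$$\partial_k^\alpha\psi(k,x+\ell)=e^{ik\cdot\ell}\big((i\ell)^\alpha\psi(k,x)+\text{terms of lower degree in }\ell\big).$$
The functions $\ell\mapsto e^{ik\cdot\ell}\ell^\alpha$ on $\Gamma$, with $k\in\mathbb T^*$, are linearly independent. Translate a nontrivial relation by $\ell$, separate the quasimomenta, and take a coefficient of highest degree. This gives a nontrivial relation among orthonormal columns, which is impossible. ∎

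**Proof of (i).** Let $V$ satisfy Theorem 4. Suppose a real linear functional $\sum_j\Lambda_j$ on $\mathcal J$ annihilates the image.

Extend $\Lambda_j$ to all Hermitian polynomials of degree at most $r$ by averaging over $K_j/\Gamma$. Then extend it complex linearly to all matrix polynomials of that degree. We have
$$\Lambda_j(M)=\sum_\alpha\operatorname{tr}\big(C_{j\alpha}\partial^\alpha M(0)\big),\qquad\Lambda_j(g\cdot M)=\Lambda_j(M)^{(g)},$$
with $C_{j\alpha}$ Hermitian. Let $\gamma=\sum_j\gamma_j$ be the corresponding kernel (4) at the points $k_j+\kappa_j$. Then $\operatorname{Tr}(W\gamma)=0$ for all $W\in Y$, so $\gamma^\natural=0$.

Each $\gamma_j$ is invariant under $K_j$. To see this, let $\psi_j^{b}$ denote the $b$-th row of $\psi_j$. The $(b,c)$ entry of $\gamma_j(x,y)$ is $\Lambda_j(M^{x,y})$, where
$$M^{x,y}=j^r\big[\psi_j^{c}(\cdot,y)^*\,\psi_j^{b}(\cdot,x)\big].$$
By (3), $g\cdot M^{g^{-1}x,g^{-1}y}=M^{x,y}$ for $g\in K_j$, which gives the invariance.

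It follows that $\gamma^\natural$ is a linear combination, with positive coefficients, of the transforms of the $\gamma_j$ by $g\in\hat G/K_j$. The corresponding clusters $(g(k_j+\kappa_j),I_j)$ satisfy the hypothesis of Lemma 8, because the original clusters are separated. Hence each $\gamma_j=0$. But
$$\gamma_j(x,y)=\sum_{|\alpha+\beta|\le r}\binom{\alpha+\beta}{\alpha}\,\partial^\alpha_k\psi_j(x)\,C_{j,\alpha+\beta}\,\partial^\beta_k\psi_j(y)^* .$$
Lemma 8 now gives $C_{j\alpha}=0$ for all $j$ and $\alpha$. So the functional is zero. ∎

**Proof of (ii).** Locally, the points $(V,\kappa)$ where transversality fails are cut out by analytic equations: the pulled-back defining equations of $S$, and the vanishing of suitable minors of their $\kappa$-derivative. Countably many such local descriptions suffice.

If the projection of this set is not thin, Lemma 6 gives an analytic map $\kappa(V)$ of such points on an open set. By Lemma 7 and Baire's theorem, that open set contains a $V$ satisfying (i). Put
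$$\mathcal V=T_JS+\operatorname{Ran}d_\kappa J\ne\mathcal J .$$
Differentiating $J(V,\kappa(V))\in S$ shows that $d_VJ[W]\in\mathcal V$ for every $W$.

On the other hand, with $A$ as in (6),
$$\dot h=\langle\psi,W\psi\rangle+[h,A].$$
By (3), $A$ is equivariant. Gauge invariance of $S$ therefore puts the jets of the commutator terms in $T_JS$. So $(j^r\langle\psi_j,W\psi_j\rangle)_j\in\mathcal V$ for every $W$, contradicting (i). ∎

**Proof of (iii).** The Zariski closure of $S$ has the same dimension and is gauge invariant. Decompose it into its nonsingular locus, the nonsingular locus of the remainder, and so on. This gives finitely many gauge-invariant analytic submanifolds. Each has codimension greater than the dimension of the domain of $J(V,\cdot)$. Transversality to them means avoiding them. ∎

## 6. Proof of Theorems 1 and 2

We apply Theorem 5 in a countable family of charts covering all separated configurations. In a chart with one cluster, write
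$$h|_{k_0+F}=\lambda\mathbf 1+u,$$
where $u$ takes values in the traceless part $\mathcal A_0$ of $\mathcal J^0$. In the chart, the stratum is $\{u=0\}$.

**Theorem 2(a).** Apply Theorem 5(ii) with $r=0$ and $S=\mathbb R\mathbf 1$. It says that $du:F\to\mathcal A_0$ is onto wherever $u=0$.

**Theorem 2(b).** Let $S_{\rm cr}\subset\mathcal J^1$ consist of the jets for which
$$u=0,\qquad du\text{ is onto},\qquad d\lambda|_{\ker du}=0.$$
This set is semialgebraic. It is gauge invariant, because on 1-jets with scalar constant term a gauge transformation is conjugation by a constant unitary matrix preserving $\mathcal A_0$.

Near a point of $S_{\rm cr}$, split $F=F'\oplus F''$ so that the partial derivative $d'u$ is invertible. The equations of $S_{\rm cr}$ are
$$u=0,\qquad d''\lambda-d'\lambda\,(d'u)^{-1}d''u=0. \tag{10}$$
They are independent, since $u$ and $d''\lambda$ can be varied freely in $\mathcal J^1$. So $S_{\rm cr}$ is an analytic submanifold of codimension $\dim F$.

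On the stratum, parametrized by $F''$, the second expression in (10) is the gradient of the eigenvalue. Transversality to $S_{\rm cr}$ therefore says that all its critical points are nondegenerate.

The band functions are locally the ordered eigenvalues of analytic matrices on a compact torus. Hence the strata and their critical sets are globally subanalytic. Such sets have finitely many components [vdDM]. The critical sets are discrete, so they are finite.

For a simple eigenvalue, consider the jets in $\mathcal J^2$ with zero linear term and degenerate quadratic term. The equivariant linear terms form a space of dimension $\dim F$, and $|\kappa|^2$ is a nondegenerate equivariant quadratic term. So these jets form an algebraic set of codimension at least $\dim F+1$. It is avoided, by Theorem 5(iii).

**Theorem 2(c).** Two critical points in different orbits are separated clusters. In $S_{{\rm cr},1}\times S_{{\rm cr},2}$, equality of the two energies is one further independent condition. The resulting set has codimension $\dim F_1+\dim F_2+1$ and is avoided.

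**Theorem 2(d).** Suppose the spectrum near $E$ lies in $[E,\infty)$; the other case is symmetric. At a point $k$ where $E$ is an eigenvalue, $h(k+\kappa)\ge E$ for small $\kappa$. Hence
$$h(k+\kappa)=E\mathbf 1+M_2(\kappa)+O(|\kappa|^3),\qquad M_2(\kappa)\ge0,$$
with $M_2$ quadratic. Since $dh=0$, part (a) gives $\dim\mathcal A=1$, and part (c) gives uniqueness of the orbit.

Let $\mathcal C$ be the closed convex semialgebraic cone of equivariant quadratic terms that are positive semidefinite for all $\kappa$. If $M_2(\kappa)$ is singular for some $\kappa\ne0$, then $M_2-\varepsilon|\kappa|^2\mathbf 1\notin\mathcal C$ for all $\varepsilon>0$. So $M_2\in\partial\mathcal C$.

The 2-jets with scalar constant term, zero linear term and quadratic term in $\partial\mathcal C$ form a gauge-invariant semialgebraic set of codimension at least $\dim F+1$. It is avoided. Thus $M_2(\kappa)\ge c|\kappa|^2$ for some $c>0$, which proves (d). ∎

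**Theorem 1.** In case (M), and in case (R) when $k\neq-k$, we have $F=\mathbb R^d$ and $\mathcal A=\mathrm{Herm}_m$, of dimension $m^2$. In case (R) with $k=-k$, we have $F=0$ and $\mathcal A\cong\mathrm{Sym}_m(\mathbb R)$, so Theorem 2(a) forces $m=1$.

For $d=3$ and $m=2$, the derivative of the traceless part of $h$ is an isomorphism. Expanding it in Pauli matrices gives the cone. The remaining assertions are those of Theorem 2. ∎

## 7. Proof of Theorem 3

For $-\Delta+V$, consider the following property:

> $(*)$ At no global maximum point of $\lambda_1$ is there a normalized eigenfunction $\psi$ for $\lambda_1$ with $\langle\psi,D\psi\rangle=0$.

A simple eigenvalue has gradient $2\langle\psi,D\psi\rangle$. So $(*)$ implies that $\lambda_1$ is multiple at every maximum point.

Property $(*)$ is open in $Y$. Indeed, along a convergent sequence of potentials violating it, a subsequence of the maximum points converges, and the eigenfunctions converge in $H^1$. It therefore suffices to find one potential with $(*)$.

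**The lattice.** Let $d=3$ and
$$\Gamma^*=\{(i,j/2,l):i,j,l\in\mathbb Z,\ i\equiv j\equiv l\bmod2\}.$$
Its Voronoi cell lies in the polytope
$$|k_1|\le1,\quad|k_2|\le\tfrac12,\quad|k_3|\le1,\quad|k_1|+\tfrac12|k_2|+|k_3|\le\tfrac98 .$$
The vertices $(\pm1,\pm\frac14,0)$ and $(0,\pm\frac14,\pm1)$ have squared length $R^2=17/16$. The other sixteen vertices have squared length $65/64$. Put
$$\eta_{1,2}=(\pm1,\tfrac14,0),\qquad\eta_{3,4}=(0,-\tfrac14,\pm1),\qquad k_0=\eta_1 .$$
The $\eta_j$ are exactly the shortest vectors of $k_0+\Gamma^*$. They span $\mathbb R^3$ and sum to zero.

The free band $\operatorname{dist}(k,\Gamma^*)^2$ therefore attains its maximum $R^2$ only at $\pm k_0$. At $k_0+\kappa$ it is at most $\min_j|\eta_j+\kappa|^2\le R^2-c|\kappa|$, for small $\kappa$.

**The potential.** Choose unit vectors $u_1,\dots,u_4\in\mathbb C^2$ whose Bloch-sphere vectors form a regular tetrahedron. The matrices $u_ju_j^*$ form a basis of $\mathrm{Herm}_2$ and sum to $2\cdot\mathbf 1$. So $\Pi_{jl}=u_j^*u_l/2$ defines an orthogonal projection of rank two on $\mathbb C^4$, with diagonal entries $1/2$.

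No $c\in\operatorname{Ran}\Pi$ has $|c_j|^2=1/4$ for all $j$. Indeed, such a vector has the form $c_j=u_j^*z$ with $z\in\mathbb C^2$. The basis property would force $zz^*=\mathbf 1/4$, which has rank two.

Define the real potential
$$V_1(x)=-\sum_{j\ne l}\Pi_{jl}\,e^{i(\eta_j-\eta_l)\cdot x}.$$
The twelve frequencies are distinct. Hence the compression of $V_1$ to the four plane waves $e^{i(\eta_j+\kappa)\cdot x}$ is $\frac12-\Pi$. We claim that $\varepsilon V_1$ has $(*)$ for all small $\varepsilon>0$.

**Verification.** Suppose this fails along a sequence $\varepsilon\to0$, with eigenfunctions $\psi$. The perturbation moves eigenvalues by $O(\varepsilon)$. After complex conjugation if necessary, the maximum points are therefore $k_0+\kappa$ with $\kappa=O(\varepsilon)$.

Averaging the Rayleigh quotient over an orthonormal basis of $\operatorname{Ran}\Pi$ gives
$$\lambda_1(k_0+\kappa)\le R^2+|\kappa|^2-\varepsilon/2 .$$
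Put $f=e^{-i\kappa\cdot x}\psi\in L^2_{k_0}$. Since $\langle\psi,D\psi\rangle=0$, we have $\|D\psi\|^2=\|Df\|^2-|\kappa|^2\ge R^2-|\kappa|^2$. Thus
$$\lambda_1(k_0+\kappa)\ge R^2-|\kappa|^2+\varepsilon\langle f,V_1f\rangle .$$
The two inequalities give $\langle f,V_1f\rangle\le-\frac12+O(\varepsilon)$.

Also $\|Df\|^2\to R^2$. So a subsequence of the $f$ converges in $H^1$ to a combination of the four normalized plane waves, with a unit coefficient vector $c$. The limit satisfies $\langle c,(\frac12-\Pi)c\rangle\le-\frac12$, so $c\in\operatorname{Ran}\Pi$. It also satisfies $\sum_j|c_j|^2\eta_j=0$, so every $|c_j|^2=1/4$. We showed that this is impossible.

**Higher dimensions.** For $d>3$, add $\sum_{j>3}\cos x_j$, with period $2\pi$ in each new variable. The lowest Bloch eigenvalue of $-\partial^2+\cos x$ is simple at every quasimomentum, because the first gap is open [MW]. Separation of variables shows that $(*)$ persists. ∎

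## 8. Further consequences

**Matrix Hill equations.** Take $d=1$, $G=\Gamma$ and any $n$, which is the setting of [JLM] up to a sign. For generic $V$, every $\theta$-eigenvalue is simple for every $\theta$. At each energy, the eigenvalue curves meet that level transversally, apart from at most one set $\{\theta,-\theta\}$ of quadratic tangencies. The Morse index changes by exactly one at each transversal intersection.

**Herring's rule.** Let $G$ be generated by $\Gamma$ and $x\mapsto-x$. At $k\ne-k$, the antiunitary involution $f\mapsto\overline{f(-x)}$ gives $\mathcal A\cong\mathrm{Sym}_m(\mathbb R)$, and $F=\mathbb R^d$. At $k=-k$, we have $F=0$, and the eigenspace has a basis of real functions of definite parity. There $\dim\mathcal A=1$ forces $m=1$.

So for generic even potentials, multiplicity $m$ has codimension $m(m+1)/2-1$. All crossings are conical Dirac points if $d=2$, and they form closed analytic curves if $d=3$.

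**Van Hove singularities.** Let $d=2$ and $G=\Gamma$. By Theorem 1 and the Morse lemma, the density of states is generically smooth outside a discrete set. At each energy in that set it has a nonzero jump or a logarithmic singularity, produced by a single orbit of critical points.

**Dispersion.** The last application uses jets of order four.

**Corollary 9.** *Let $d=2$ and $G=\Gamma$, and let $P_j$ be the projection onto the $j$-th Bloch band. For generic $V$ and every $j$,*
$$\|e^{-itH_V}P_j\|_{L^1\to L^\infty}\le C_j(1+|t|)^{-3/4}.$$

*Proof.* Consider a scalar 4-jet, with its linear term removed. If its Hessian has rank one, eliminate the nondegenerate variable by the implicit function theorem, obtaining a reduced function of one variable. Call the jet bad if its Hessian is zero, or if the Hessian has rank one and the third and fourth derivatives of the reduced function both vanish.

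Bad jets form a semialgebraic set of codimension three. By Theorem 5(iii), they do not occur at points where $F=\mathbb R^2$. At the remaining points, $k=-k$ in case (R), the Hessian is nondegenerate by Theorem 1(b).

The kernel of $e^{-itH_V}P_j$ is locally an oscillatory integral in $k$ with phase $-t(\lambda_j(k)-k\cdot v)$, where $v=(x-y)/t$. Its amplitude is smooth in $k$, uniformly in $x$ and $y$, because $H^2(\mathbb T)\subset L^\infty$. For large $v$ the phase is nonstationary.

For bounded $v$, use a finite partition of unity. Near a stationary point, stationary phase in one variable gives a factor $|t|^{-1/2}$. In the other variable, a derivative of the reduced phase of order two, three or four is bounded away from zero. Van der Corput's lemma [St, Chapter VIII] gives a further factor $|t|^{-1/4}$. ∎
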